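\documentclass[aps,onecolumn,a4paper]{revtex4}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\mean}[1]{\left\langle #1\right\rangle}
\newcommand{\tw}{t_\mathrm{w}}
\newcommand{\Tc}{T_\mathrm{c}}
\DeclareMathOperator{\Lim}{Lim}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title{The $p^4$ Law for Spin Glasses on the Hypercube}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the zero-overlap propagator of the Edwards-Anderson model on the fixed connectivity hypercube, when first the dimension and then the connectivity go to infinity. Simulations of this model suggested the $p^4$ law of replica field theory. Without using the replica trick, we prove that: (i) at every temperature, the equilibrium correlation function at distance $r$ is the square of an explicit integral of the Parisi order parameter, (ii) in the whole spin glass phase its Fourier transform obeys the $p^4$ law, with an amplitude fixed by the density of overlaps at zero, and (iii) any quench or annealing whose free energy density approaches the equilibrium one has the same propagator. For finite connectivity we show that the nonequilibrium susceptibility grows at most as the cube of the coherence length.
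\end{abstract}
\maketitle

\section{Introduction}

Spin glasses (SG) are magnets with frozen random interactions of both signs. Their mean field (MF) theory is Parisi's solution of the Sherrington-Kirkpatrick (SK) model, which contains no notion of space. Spatial correlations were predicted by expanding a replica field theory to Gaussian order around this solution~\cite{DK,DKT}. The strongest singularity appears for two replicas with zero mutual overlap. Their propagator should diverge as the inverse fourth power of the Euclidean momentum at all temperatures below $\Tc$. This is the $p^4$ law. The $q=0$ sector is the one explored by two independent quenches of a large sample, and also by two equilibrium systems with slightly different parameters~\cite{Kondor}.

Fern\'andez, Martin-Mayor, Parisi and Seoane~\cite{FMPS} proposed a MF model in which the prediction can be tested. The spins sit on the vertices of a $D$-dimensional hypercube, and each interacts with $z$ of its $D$ neighbors. They computed the correlation function in the paramagnetic phase. In the SG phase they found numerical evidence for the $p^4$ law, from quenches with $z=6$, $D\le22$ and $T=0.7\Tc$.

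The rigorous theory of high dimensional spin glasses has advanced recently. The free energy is known to converge to the SK value (see~\cite{MMP} and references therein). Local overlaps converge to the Parisi hierarchy, and, in a random field, the mean squared correlation of two nearby spins tends to the second moment of the overlap distribution~\cite{ALMP}. That limit does not depend on the distance, and its analogue in the $q=0$ sector is zero. The propagator is a term of order $D^{-r}$ at distance $r$, which these results do not reach. We know of no proof of the $p^4$ law in any microscopic model.

Here we give one for the model of Ref.~\cite{FMPS}, in the limit of large connectivity. Let $\zeta(q)$ be the cumulative distribution function of the Parisi measure, and put
\begin{equation}\label{eq:ar}
\Lambda(q)=\beta\int_q^1\zeta(s)\,ds,\qquad a_r=(r+1)\int_0^1\Lambda(q)^r\,dq .
\end{equation}
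We show that the correlation function, summed over the sites at Hamming distance $r$, tends to $a_r^2$. Below $\Tc$ this grows linearly with $r$, which is the $p^4$ law in real space. The exponent was predicted in Refs.~\cite{DK,DKT}, and a double integral of the form of our Eq.~\eqref{eq:G} was obtained with replicas by Kondor~\cite{Kondor}. Our contribution is the proof, valid at all temperatures, and its extension to states out of equilibrium. The main point is that the propagator is the \emph{square} of a quantity that the free energy controls.

The paper is organized as follows. Section~\ref{sec:model} defines the model, and Sect.~\ref{sec:methods} states the known results that we use. The observables are introduced in Sect.~\ref{sec:obs}. Sections~\ref{sec:eq} and~\ref{sec:neq} contain the equilibrium and the nonequilibrium results, and Sect.~\ref{sec:concl} our conclusions. The longer proofs are given in four appendices.

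\section{Models}\label{sec:model}

Let $N=2^D$ and let $\mathcal G$ be a spanning subgraph of the hypercube $\{0,1\}^D$ in which every site has $z\ge3$ neighbors. The energy of the Ising spins is
\begin{equation}
\mathcal H=-\frac1{\sqrt z}\sum_{e=\{x,y\}\in\mathcal G}J_e\,\sigma_x\sigma_y ,
\end{equation}
with independent symmetric couplings $J_e=\pm1$. Standard Gaussian couplings will appear only as a tool. We write $\E$ for the disorder average at fixed $\mathcal G$, $\mean{\cdot}$ for the thermal average, and $\pi_J$ for the Gibbs measure at $\beta=1/T$. In these units the Bethe critical point solves $(z-1)\tanh^2(\beta/\sqrt z)=1$, so that $\Tc\to1$ for large $z$. The energy is invariant under the gauge transformations $\sigma_x\to\varepsilon_x\sigma_x$, $J_{xy}\to\varepsilon_x\varepsilon_yJ_{xy}$, with $\varepsilon_x=\pm1$.

The thermodynamic limit is always taken first:
\begin{equation}
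\Lim F=a\quad\text{means}\quad\lim_{z\to\infty}\limsup_{D\to\infty}|F-a|=0 .
\end{equation}
The symbol $o(\cdot)$ refers to $D\to\infty$ at fixed $z$.

\subsection{The fixed connectivity hypercube}

The distance $|x-y|$ is the Hamming distance, called the postman metrics in Ref.~\cite{FMPS}. It is the square of the Euclidean distance. All our paths are self-avoiding.

Let $R_D=\lfloor(\log D)^{1/4}\rfloor$. A \emph{detour} is either a cycle of $\mathcal G$ with at most $\sqrt D$ edges, or a path with $\ell\le\sqrt D$ edges whose ends satisfy $|x-y|<\ell$ and $|x-y|\le R_D$. A sequence of graphs is \emph{admissible} if there are sets $B$ of $o(N)$ sites that meet every detour.

\begin{lemma}\label{lem:graph}
Fix $z$ and, for each $D$, draw $\mathcal G$ uniformly among the $z$-regular spanning subgraphs of the hypercube. The resulting sequence is almost surely admissible.
\end{lemma}

The proof is in Appendix~\ref{ap:graph}. This uniform ensemble is the one that the algorithm of Ref.~\cite{FMPS} is meant to sample. From now on we fix, for each $z$, any admissible sequence and its sets $B$. For fixed $n$ and all but $o(N)$ sites $x$, the ball of radius $n$ around $x$ in $\mathcal G$ is then a tree, in which the graph distance from $x$ equals the Hamming distance.

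\section{Analytical Methods}\label{sec:methods}

For a probability measure on $[0,1]$ with distribution function $\zeta$, let $\Phi(q,h)$ solve
\begin{equation}\label{eq:pde}
\partial_q\Phi+\frac t2\left(\Phi''+\zeta\,\Phi'^2\right)=0,\qquad\Phi(1,h)=\log2\cosh h ,
\end{equation}
where primes are derivatives in $h$. In a Gaussian field of variance $v$, the Parisi functional is
\[
\mathcal P_{t,v}=\E\,\Phi(0,\sqrt v\,g)-\frac t2\int_0^1q\,\zeta(q)\,dq ,
\]
with $g$ standard normal. It is jointly continuous in $t$, $v$ and the measure, and it has a unique minimizer $\mu_{t,v}$~\cite{AC1}. Hence $\mu_{t,v}$ is weakly continuous in $(t,v)$. The Parisi measure in Eq.~\eqref{eq:ar} is $\mu=\mu_{\beta^2,0}$.

We denote by $\mathrm{RPC}(\mu)$ the law of the overlap array $(Q^{ab})$ of the Ruelle cascade with overlap distribution $\mu$, with $Q^{aa}=1$. It depends continuously on $\mu$~\cite{Panchenko}. Apart from textbook facts, we rely on four results.

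\textbf{1. Self-consistency}~\cite{AC2}. For $\mu$ and $t=\beta^2$, the function $\Phi$ is even and convex in $h$, and its $h$-derivatives of all positive orders are bounded and jointly continuous. Let $dX_q=\beta^2\zeta(q)\Phi'(q,X_q)\,dq+\beta\,dW_q$ and $X_0=0$, with $W$ a Brownian motion. Then $\E\,\Phi'(q,X_q)^2=q$ on the support of $\mu$.

\textbf{2. Full replica symmetry breaking}~\cite{Lopatto}. For $\beta>1$ the support of $\mu$ is an interval $[0,q_\mathrm{EA}]$ with $q_\mathrm{EA}>0$.

\textbf{3. Variance profiles} (Theorem~3.1 and Sect.~4 of Ref.~\cite{ALMP}). Fix $t,v>0$. Consider $N$ spins with Boltzmann weight
\[
\exp\Big(\sum_{x<y}\sqrt{V_{xy}}\,g_{xy}\sigma_x\sigma_y+\sqrt v\sum_xg_x\sigma_x\Big),
\]
where the $g$'s are independent standard normal variables and $V_{xy}=V_{yx}\ge0$. Then $f(V)=N^{-1}\E\log Z$ is concave in $V$. Suppose moreover that $N\to\infty$, that the sums $t_x=\sum_{y\ne x}V_{xy}$ stay uniformly bounded, and that the site averages of $(t_x-t)^2$ and of $\sum_{y\neq x}V_{xy}^2$ tend to zero. Then $f(V)\to\min\mathcal P_{t,v}$. Also, outside a vanishing fraction of the sites $x$, the array of local overlaps $t^{-1}\sum_{y\ne x}V_{xy}\sigma_y^a\sigma_y^b$ converges in law to $\mathrm{RPC}(\mu_{t,v})$.

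\textbf{4. Local rules on the tree}~\cite{BSV}. Suppose that a square integrable process on the $z$-regular tree is an automorphism-equivariant function of independent, identically distributed site variables. Then its correlation coefficient at distance $r$ is at most $(r+1-2r/z)(z-1)^{-r/2}$ in absolute value.

\section{Observables}\label{sec:obs}

\textbf{1. Spatial correlation functions.} For two real replicas let $q_x=\sigma_x^{(1)}\sigma_x^{(2)}$. Following Ref.~\cite{FMPS}, we consider
\begin{equation}
\hat C_4(r)=\frac1N\sum_{x,y:\ |x-y|=r}\E\mean{q_xq_y}.
\end{equation}
Its Fourier transform $G(k)$ is obtained by multiplying $\hat C_4(r)$ by the mean of $(-1)^{\boldsymbol k\cdot\boldsymbol r}$ over the displacements of length $r$, and summing over $r$. Here $\boldsymbol k\in\{0,1\}^D$ has length $k$. If $k/D\to p$, that mean tends to $(1-2p)^r$. The propagator of the infinite system is therefore
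\begin{equation}\label{eq:Gdef}
G(p)=\sum_{r\ge0}\hat C_4(r)\,(1-2p)^r,\qquad0<p<1,
\end{equation}
where $\hat C_4$ is the limiting correlation function. Since $p$ is the square of a Euclidean momentum, the $p^4$ law reads $G(p)\propto p^{-2}$.

\textbf{2. Free energy excess.} A \emph{state} $\nu$ assigns a probability $\nu_J(\sigma)$ to each sample. Its free energy density exceeds the equilibrium one by $T\Delta(\nu)$, where
\begin{equation}
\Delta(\nu)=\frac1N\,\E\sum_\sigma\nu_J(\sigma)\log\frac{\nu_J(\sigma)}{\pi_J(\sigma)}\ge0 .
\end{equation}
We use two kinds of states.

A \emph{static} state is the Gibbs measure with weight $e^{-\beta\mathcal H+\mathcal H'}$, averaged over a random perturbation $\mathcal H'(\sigma)$ independent of $J$. The couplings may be binary or Gaussian, and $\mathcal H'=0$ is allowed.

A \emph{dynamic} state is the law at time $\tw$ of the Metropolis or heat bath dynamics, with binary couplings, started from independent fair spins. Each site is updated at the rings of a Poisson clock of rate one. The bath temperature may follow any prescribed schedule. Both $\tw$ and the schedule may depend on $z$, but not on $D$.

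\textbf{3. Path correlations.} For a directed path $\gamma=(x_0,\dots,x_r)$ of $\mathcal G$, let $J_\gamma$ be the product of its couplings. We define the gauge invariant correlation and the average over paths,
\begin{equation}
g_\gamma(\nu)=z^{r/2}\,\E\big[J_\gamma\mean{\sigma_{x_0}\sigma_{x_r}}_\nu\big],\qquad
\Av[F_\gamma]=\frac1{Nz^r}\sum_\gamma F_\gamma .
\end{equation}
A fraction at most $r^2/z$ of the walks of length $r$ fail to be paths, so $\Av[1]=1-O(1/z)$. A \emph{product weight} is a function $w_\gamma=\prod_{j=0}^rw_j(x_j)$ with nonrandom $w_j(x)\in[-1,1]$.

In a static state, $g_\gamma$ is a cumulant. The derivative of $\mean{\sigma_{x_0}\sigma_{x_r}}$ with respect to the $r$ couplings of $\gamma$ is $(\beta/\sqrt z)^r$ times the joint thermal cumulant of
\[
\sigma_{x_r}\sigma_{x_0},\ \sigma_{x_0}\sigma_{x_1},\ \dots,\ \sigma_{x_{r-1}}\sigma_{x_r}.
\]
For Gaussian couplings, integration by parts replaces $J_\gamma$ by this derivative. For binary couplings one obtains its average over $[-1,1]^r$, and on that cube the cumulant varies by $O(z^{-1/2})$. Expanding the cumulant in moments gives, uniformly in $\gamma$,
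\begin{equation}\label{eq:cum}
g_\gamma=\beta^r\sum_\alpha\omega_\alpha\,\E\Big\langle\prod_{j=0}^ru_{x_j}^{\alpha(j)\alpha(j+1)}\Big\rangle+O(z^{-1/2}),\qquad u_x^{ab}=\sigma_x^a\sigma_x^b .
\end{equation}
Here $\alpha$ runs over the partitions of $\{0,\dots,r\}$, $\alpha(j)$ labels the block of $j$, and $\alpha(r+1)=\alpha(0)$. For a partition with $n$ blocks, $\omega_\alpha=(-1)^{n-1}(n-1)!$. Each block has its own replica $\sigma^a$, and all replicas share $J$ and $\mathcal H'$.

\section{Equilibrium Results}\label{sec:eq}

To select the $q=0$ sector, we give the two replicas infinitesimally different samples. The first is in equilibrium with $J$ and the second with $J'$. We obtain $J'$ from $J$ by redrawing the couplings that touch $B$, and redrawing each of the others independently with probability $D^{-1/4}$. On average only $o(N)$ couplings change, so the second replica has vanishing free energy excess in the original sample. We shall see below that the overlap of the two replicas tends to zero.

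\begin{theorem}\label{th:eq}
For every $\beta>0$ and $r\ge0$, the equilibrium correlation function in the $q=0$ sector satisfies $\Lim\hat C_4(r)=a_r^2$.
\end{theorem}

The proof rests on two propositions, in which $\beta$ and $r\ge1$ are fixed and $\sup_w$ runs over product weights. The first says that states of nearly minimal free energy have nearly the same path correlations. It is proved in Appendix~\ref{ap:stab}.

\begin{proposition}\label{pr:stab}
For every $\eta>0$ there are $\Delta_0>0$ and $z_0$ with the following property. If $z\ge z_0$, and $\nu,\nu'$ are static or dynamic states with $\limsup_D\Delta\le\Delta_0$, then
\[
\limsup_{D\to\infty}\,\sup_w\big|\Av\big[w_\gamma\big(g_\gamma(\nu)-g_\gamma(\nu')\big)\big]\big|\le\eta .
\]
The two states need not have the same law of the couplings.
\end{proposition}

The second supplies states in which the path correlations can be computed. It is proved in Appendix~\ref{ap:ref}.

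\begin{proposition}\label{pr:ref}
For every $\delta>0$ there are a static state $\nu^\delta$ with $\Delta(\nu^\delta)\le2\delta$ and a number $a_r^\delta$ such that
\[
\Lim\,\sup_w\big|\Av\big[w_\gamma\big(g_\gamma(\nu^\delta)-a_r^\delta\big)\big]\big|=0,\qquad\lim_{\delta\to0}a_r^\delta=a_r .
\]
\end{proposition}

Taking $\nu'=\nu^\delta$ and letting $\delta\to0$, we find for static and dynamic states alike
\begin{equation}\label{eq:key}
\Lim\Delta(\nu)=0\quad\Longrightarrow\quad\Lim\,\sup_w\big|\Av\big[w_\gamma\big(g_\gamma(\nu)-a_r\big)\big]\big|=0 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{th:eq}]
The case $r=0$ is trivial. For $x\neq y$, expand $\mean{\sigma_x\sigma_y}=\sum_SF_{xy}(S)\prod_{e\in S}J_e$ over sets of edges, as in Chatterjee's work on chaos~\cite{Chatterjee}. Parseval's identity gives $\sum_SF_{xy}(S)^2\le1$. By gauge symmetry, $F_{xy}(S)=0$ unless $x$ and $y$ are exactly the sites of odd degree in $S$. With $\rho=1-D^{-1/4}$,
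\begin{equation}
\E\mean{q_xq_y}=\sum_{S\text{ avoiding }B}\rho^{|S|}F_{xy}(S)^2 .
\end{equation}
The sets with $|S|>\sqrt D$ contribute at most $\exp(-D^{1/4})$. For each $x$, only $o(N)$ sites $y$ are within graph distance $\sqrt D$, so the mean square of the overlap $N^{-1}\sum_xq_x$ tends to zero. The contribution of these sets to $\hat C_4(r)$ is at most $D^r\exp(-D^{1/4})=o(1)$.

A set with $|S|\le\sqrt D$ that avoids $B$ has no cycles. If it has just two odd sites, it is a path. It is not a detour, so its length is $|x-y|$ whenever $|x-y|\le R_D$. Conversely, a path of length $r\le R_D$ that avoids $B$ has its ends at distance $r$. Only $o(N)$ paths of length $r$ meet $B$. Therefore, writing $g_\gamma=g_\gamma(\pi)$,
\begin{equation}\label{eq:square}
\hat C_4(r)=\Av[g_\gamma^2]+o(1).
\end{equation}

By Eq.~\eqref{eq:cum}, $g_\gamma$ is bounded. Up to $O(z^{-1/2})$, it is also a signed mixture of product weights, of total mass at most $\beta^r\sum_\alpha|\omega_\alpha|$: each fixed configuration of the replicas gives one such weight. Since $\Delta(\pi)=0$, Eq.~\eqref{eq:key} applies uniformly to these weights, and $\Lim\Av[g_\gamma(g_\gamma-a_r)]=0$. The weight $w=1$ gives $\Lim\Av[g_\gamma]=a_r$. Thus $\Lim\Av[g_\gamma^2]=a_r^2$.
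\end{proof}

\subsection{Paramagnetic phase}

For $\beta\le1$ the Parisi measure is concentrated at $q=0$. Then $\Lambda(q)=\beta(1-q)$ and $a_r^2=\beta^{2r}$. This is the large $z$ limit of the expression $z(z-1)^{r-1}\tanh^{2r}(\beta/\sqrt z)$ found in Ref.~\cite{FMPS}. At $\Tc$ it gives $G(p)=1/(2p)$, the usual critical propagator.

\subsection{SG phase}

Below $\Tc$, long distances are governed by the Parisi measure near $q=0$. The following facts are derived in Appendix~\ref{ap:parisi}.

\begin{lemma}\label{lem:parisi}
For $\beta>1$ one has $\Lambda(0)=1$, and the density of the Parisi measure at zero, $P_0=\lim_{q\to0}\zeta(q)/q$, exists and satisfies $0<P_0<\infty$.
\end{lemma}

\begin{theorem}[The $p^4$ law]\label{th:p4}
For every $0<T<1$, the equilibrium propagator in the $q=0$ sector is
\begin{equation}\label{eq:G}
G(p)=\int_0^1\!\!\int_0^1\frac{1+(1-2p)\Lambda(q)\Lambda(q')}{\big[1-(1-2p)\Lambda(q)\Lambda(q')\big]^3}\,dq\,dq' .
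\end{equation}
Moreover,
\begin{equation}\label{eq:law}
\Lim\hat C_4(r)\sim\frac{\pi T}{2P_0}\,r\quad(r\to\infty),\qquad G(p)\sim\frac{\pi T}{8P_0}\,\frac1{p^2}\quad(p\to0).
\end{equation}
\end{theorem}

\begin{proof}
Since $0\le\Lambda\le1$, we may insert $a_r^2$ in Eq.~\eqref{eq:Gdef} and use $\sum_r(r+1)^2s^r=(1+s)/(1-s)^3$. This gives Eq.~\eqref{eq:G}. By Lemma~\ref{lem:parisi}, $\Lambda$ is strictly decreasing and $1-\Lambda(q)\sim\beta P_0q^2/2$ at the origin. Laplace's method yields
\[
\int_0^1\Lambda(q)^r\,dq\sim\Big(\frac{\pi}{2\beta P_0\,r}\Big)^{1/2},
\]
which proves the first relation in Eq.~\eqref{eq:law}. The second follows from $\sum_rr(1-2p)^r\sim(2p)^{-2}$.
\end{proof}

As an informal check, take $\tau=1-T$ small and use the customary approximation $\zeta(q)=2q$ for $q<\tau$, $\zeta(q)=1$ beyond. Then $a_r\approx1+r\tau$ for $r\tau^2\ll1$. Thus $G\approx s^{-1}(1+2\tau/s+2\tau^2/s^2)$ with $s=2p$, for $\tau^2\ll s\ll1$. This is the near infrared form of the zero-overlap propagator in Ref.~\cite{DKT}.

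\section{Nonequilibrium Results}\label{sec:neq}

Now the two replicas have the same couplings and evolve independently, as in Ref.~\cite{FMPS}. No perturbation is needed. The SG susceptibility is $\chi_\mathrm{SG}=\sum_r\hat C_4(r,\tw)$, and the coherence length is $\xi=\sum_rr\,\hat C_4(r,\tw)/\chi_\mathrm{SG}$.

\subsection{Finite connectivity}

Let $c_r(\tw)$ be the spin correlation at distance $r$ for the same dynamics on the $z$-regular tree with all $J_e=1$.

\begin{proposition}\label{pr:tree}
Fix $z\ge3$ and $\tw$. As $D\to\infty$, the function $\hat C_4(r,\tw)$ converges, for $r\ge1$, to
\begin{equation}\label{eq:tree}
z(z-1)^{r-1}c_r(\tw)^2\le\frac z{z-1}\,(r+1)^2 .
\end{equation}
The limits of $\chi_\mathrm{SG}$, of $\xi$, and of $G(k)$ with $k/D\to p$, are given by the corresponding sums. They satisfy $\chi_\mathrm{SG}\le3(2\xi+1)^3$.
\end{proposition}

\begin{proof}
The spin $\sigma_x(\tw)$ can feel a site at graph distance $n$ only if $n$ clocks ring in order along a path. This has probability at most $(z\tw)^n/n!$. Also $\mean{\sigma_x}=0$, by spin reversal symmetry. Hence $\mean{\sigma_x\sigma_y}$ decays faster than any exponential of the graph distance, uniformly in $D$ and $J$. All sums may therefore be cut off at a large graph distance independent of $D$.

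Around all but $o(N)$ sites the graph is a tree, where a gauge transformation removes the signs. Thus $\mean{\sigma_{x_0}\sigma_{x_r}}=J_\gamma c_r+o(1)$ for all but $o(N)$ paths, which gives the limits. On the tree, $\sigma(\tw)$ is an equivariant function of the initial spins, the clocks and the update variables. Result 4 gives
\begin{equation}\label{eq:bsv}
|c_r(\tw)|\le(r+1)(z-1)^{-r/2},
\end{equation}
and the inequality in Eq.~\eqref{eq:tree} follows. Finally, by Markov's inequality the distances $r\le2\xi$ carry at least half of $\chi_\mathrm{SG}$. Hence $\chi_\mathrm{SG}\le3\sum_{r\le2\xi}(r+1)^2\le3(2\xi+1)^3$.
\end{proof}

In particular, the law $\xi\propto\log\tw$ proposed in Ref.~\cite{FMPS} requires $\chi_\mathrm{SG}=O(\log^3\tw)$ at $D=\infty$.

\subsection{Large connectivity}

\begin{theorem}\label{th:dyn}
Suppose that the waiting times and cooling schedules satisfy $\Lim\Delta=0$, that is, the free energy density approaches its equilibrium value at temperature $T$. Then $\Lim\hat C_4(r,\tw)=a_r^2$ for every $r$. If $T<1$ and $k/D\to p\in(0,1)$, then $\Lim G(k)$ is the propagator of Eq.~\eqref{eq:G}.
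\end{theorem}

\begin{proof}
Let $r\ge1$. At $D=\infty$ we have $\Av[g_\gamma]=(1-1/z)^{r-1}z^{r/2}c_r$. Equation~\eqref{eq:key} with $w=1$ shows that $z^{r/2}c_r\to a_r$. Hence the left side of Eq.~\eqref{eq:tree} tends to $a_r^2$. The bound in Eq.~\eqref{eq:tree} lets us pass to the limit in Eq.~\eqref{eq:Gdef} by dominated convergence.
\end{proof}

A similar hypothesis underlies the link between statics and dynamic response in Ref.~\cite{FMPP}. We do not prove that a Metropolis quench satisfies it. What the theorem gives without any hypothesis is an alternative: at large $z$, either the propagator approaches Eq.~\eqref{eq:G}, or the free energy excess fails to vanish.

\section{Conclusions}\label{sec:concl}

We have obtained the zero-overlap correlation function of the hypercube spin glass at every positive temperature, in the limit of large connectivity. It obeys the $p^4$ law throughout the SG phase, with amplitude $\pi T/(8P_0)$. The exponent has three sources: the correlation function is a square, $\Lambda(0)=1$, and the overlap density at $q=0$ is finite and positive. The same propagator describes any quench or annealing that reaches the equilibrium free energy density.

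Our argument gives no rate in $z$, so it does not settle the exponent at $z=6$. In equilibrium, the Fourier transform is taken after the limits in $D$ and $z$. Whether a simple quench reaches the equilibrium free energy density remains open.

\appendix

\section{Counting graphs}\label{ap:graph}

We prove Lemma~\ref{lem:graph}. Let $M=zN/2$ and $D\ge2z$. A $k$-regular bipartite graph on $N$ sites has at least $(k/e)^{N/2}$ perfect matchings, by the van der Waerden bound~\cite{vLW}. Remove $z$ matchings from the hypercube one after another. A given $z$-regular subgraph arises in at most $(z!)^{N/2}$ ways. The number of these subgraphs is therefore at least $[D/(2ez)]^M$.

Consider a detour of length $\ell$ whose ends are at distance $d$, with $d=0$ for a cycle. It uses at most $d+(\ell-d)/2$ different directions. Since $d\le\min(R_D,\ell-2)$, at least $(\ell-d)/2\ge\ell/(R_D+2)$ of its steps repeat an earlier direction.

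Let $\eta=(\log D)^{-1/4}$. We count the graphs that contain site-disjoint detours with a total of $m\ge\eta N$ edges. Necessarily $m\le N$. There are at most $2^N$ choices for the starting sites, $2^N$ for the list of lengths, and $2^N$ for the positions of the repeating steps. A repeating step has at most $\sqrt D$ possible directions, and any other step at most $D$. The remaining edges, listed by their even endpoints, can be chosen in at most $D^{M-m}$ ways. These graphs thus have probability at most
\[
\big[\,8\,(2ez)^{z/2}\,D^{-\eta/(2R_D+4)}\big]^N ,
\]
which is summable in $D$. For any other graph, let $B$ consist of the sites of a maximal disjoint family of detours. Then $|B|\le2\eta N$, and $B$ meets every detour. The Borel-Cantelli lemma concludes the proof.

\section{Stability of the path correlations}\label{ap:stab}

We prove Proposition~\ref{pr:stab}. Constants $C$ depend only on $\beta$ and $r$. Constants $C_L$ may also depend on an integer cutoff $L\ge2$. We write $\E_\nu=\E\mean{\cdot}_\nu$, and $\|\cdot\|$ for the Euclidean norm.

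\subsection{Reduction to a product of matrices}

Give each edge one of $r$ colors. Let $A_j$ be the symmetric matrix with entries $J_e/\sqrt z$ on the edges of color $j$ and zero elsewhere. Put $W_j=\mathrm{diag}(w_j)$ and $M_j=A_jW_j$, and define
\[
O=W_0\sigma\cdot M_1\cdots M_r\,\sigma .
\]
A walk contributes to $O$ only if its $j$th edge has color $j$. For independent uniform colors, this has probability $r^{-r}$ if its edges are distinct, and zero otherwise. A walk with distinct edges that is not a path contains a short cycle, and there are $o(N)$ such walks. Hence $\Av[w_\gamma g_\gamma(\nu)]$ is the mean over colorings of $r^r\E_\nu O/N$, up to $o(1)$. It suffices to compare $\E_\nu O/N$ with $\E_{\nu'}O/N$, uniformly in the coloring and in $w$.

\subsection{Two estimates on local fields}

Call a vector \emph{$j$-free} if it depends only on $\sigma$ and on the couplings of colors other than $j$.

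In a static state, condition on $\sigma$, on $\mathcal H'$, and on all couplings except those of color $j$ at a site $x$. Let $\E_0$ be the a priori average over these last couplings, of which there are at most $z$. Their conditional density is $e^U/\E_0e^U$, where $U$ is the logarithm of the Gibbs probability of $\sigma$. We have $|\partial U/\partial J_e|\le2\beta/\sqrt z$. Gaussian concentration, or the bounded differences inequality in the binary case, gives $\E_0e^{2(U-\E_0U)}\le e^{8\beta^2}$. By the inequalities of Jensen and Cauchy-Schwarz, for every $F\ge0$,
\begin{equation}\label{eq:star}
\E_\nu[F\mid\text{rest}]\le e^{4\beta^2}(\E_0F^2)^{1/2}.
\end{equation}

Define $\phi_*^j=M_j^{\mathsf T}\cdots M_1^{\mathsf T}W_0\sigma$ and $\psi_*^j=M_{j+1}\cdots M_r\sigma$. Our first estimate is that, for both kinds of states and $D$ large,
\begin{equation}\label{eq:second}
\E_\nu\|\phi_*^j\|^2+\E_\nu\|\psi_*^j\|^2\le CN .
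\end{equation}
In a static state, Eq.~\eqref{eq:star} with $F=(A_j\theta)_x^2$ gives $\E_\nu\|A_j\theta\|^2\le C\,\E_\nu\|\theta\|^2$ for $j$-free $\theta$, and we iterate. In a dynamic state, each component is $z^{-n/2}$ times a sum over walks of some length $n\le r$ with distinct edges. Its terms have the form $J_\gamma\sigma_y$, with coefficients in $[-1,1]$. On a tree, for a given endpoint $y$, at most $z^i$ endpoints lie at distance $2i$ from $y$. By Eq.~\eqref{eq:bsv}, whose proof does not use this appendix, the mean square of the component is at most $\sum_{i\le n}(2i+1)[z/(z-1)]^i+o(1)$. The exceptional sites contribute $o(N)$ in total.

Our second estimate holds for any state and any $j$-free $\theta\in[-1,1]^N$:
\begin{equation}\label{eq:tail}
\E_\nu\sum_x\big(|(A_j\theta)_x|-L\big)_+^2\le CN\big(\Delta(\nu)+e^{-L^2/16}\big).
\end{equation}
To see this, put $h_x=(A_j\theta)_x$ and $Y_x=(|h_x|-L)_+^2/16$. Since $\E_0e^{h_x^2/4}\le\sqrt2$, we have $\E_0(e^{Y_x}-1)^2\le\sqrt2\,e^{-L^2/8}$. In the Gibbs state, Eq.~\eqref{eq:star} then gives $\E_\pi[e^{Y_x}\mid\text{rest}]\le1+Ce^{-L^2/16}$. Sites of equal parity share no edge, so successive conditioning yields
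\[
\log\E_\pi\exp\sum_{x\text{ even}}Y_x\le CNe^{-L^2/16}.
\]
The same holds for odd sites. Equation~\eqref{eq:tail} follows from the entropy inequality $\E_\nu F\le N\Delta(\nu)+\log\E_\pi e^F$.

\subsection{A smooth substitute for the observable}

The observable $O$ can depend strongly on a single coupling, so we replace it by one that cannot. Set $\phi^0=W_0\sigma$ and $\psi^r=\sigma$. For auxiliary vectors $\phi^j,\psi^j$, $1\le j<r$, let
\[
\mathcal L(\phi,\psi)=\sum_{j=1}^r\phi^{j-1}\cdot M_j\psi^j-\sum_{j=1}^{r-1}\phi^j\cdot\psi^j .
\]
The sums telescope to $\mathcal L(\phi_*,\psi)=\mathcal L(\phi,\psi_*)=O$. Since $\mathcal L$ is affine in each argument,
\begin{equation}\label{eq:tele}
\mathcal L-O=\sum_{j=1}^{r-1}(\phi^j-\phi_*^j)\cdot(M_{j+1}\psi^{j+1}-\psi^j)
=\sum_{j=1}^{r-1}(M_j^{\mathsf T}\phi^{j-1}-\phi^j)\cdot(\psi^j-\psi_*^j).
\end{equation}
Let $K=L^r$. Let the components of the auxiliary vectors range over the grid $K^{-2}\mathbb Z\cap[-K,K]$, and define
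\[
\tilde O=\frac1K\log\sum_\psi\Big(\sum_\phi e^{-K\mathcal L(\phi,\psi)}\Big)^{-1}.
\]
This function is gauge invariant, because the grid is symmetric. It differs from $\max_\psi\min_\phi\mathcal L$ by at most $CN(\log K)/K$.

The function $\mathcal L$ is affine in $J_e$, with slope at most $2K^2/\sqrt z$. Derivatives of the logarithm of a sum of exponentials are bounded in terms of the derivatives of the exponents, whatever the number of terms. Thus, for all real couplings,
\begin{equation}\label{eq:der}
|\partial_{J_e}\tilde O|\le2K^2z^{-1/2},\qquad|\partial_{J_e}^n\tilde O|\le C_Lz^{-n/2}\quad(n=2,3).
\end{equation}

To bound the max-min from below, choose $\psi^{r-1},\dots,\psi^1$ in turn. Each component of $\psi^j$ is the grid point of $[-L^{r-j},L^{r-j}]$ nearest to the same component of $M_{j+1}\psi^{j+1}$. Then $\psi^{j+1}$ is $(j+1)$-free and bounded by $L^{r-j-1}$. Equation~\eqref{eq:tail} gives
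\[
\E_\nu\|M_{j+1}\psi^{j+1}-\psi^j\|^2\le CN\big[K^2(\Delta+e^{-L^2/16})+K^{-4}\big].
\]
We insert this in the first form of Eq.~\eqref{eq:tele}, together with $\|\phi^j-\phi_*^j\|\le K\sqrt N+\|\phi_*^j\|$ and Eq.~\eqref{eq:second}. For the upper bound, choose $\phi^1,\dots,\phi^{r-1}$ by rounding $M_j^{\mathsf T}\phi^{j-1}$ into $[-L^j,L^j]$, and use the second form. The result is
\begin{equation}\label{eq:approx}
\frac1N\,\E_\nu|\tilde O-O|\le C\Big[\frac{\log K}K+K^2e^{-L^2/32}+K^2\sqrt{\Delta(\nu)}\Big].
\end{equation}

\subsection{Concentration}

Consider the Gibbs state with Gaussian couplings. We use an observation from Refs.~\cite{AL,MMP,ALMP}: given one configuration, the disorder is strongly log-concave. Indeed, the variables $\tilde J_{xy}=J_{xy}\sigma_x\sigma_y$ have a density proportional to
\[
\exp\Big(-\frac12\|\tilde J\|^2+\frac\beta{\sqrt z}\sum_e\tilde J_e-\log Z(\tilde J)\Big),
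\]
and $\log Z$ is convex. For such a law, $\log\E e^{F-\E F}\le\frac12\sup\|\nabla F\|^2$~\cite{BGL}. By gauge invariance $\tilde O$ is a function of $\tilde J$, and Eq.~\eqref{eq:der} gives $\|\nabla\tilde O\|^2\le2K^4N$. Let $m$ be the mean of $\tilde O/N$ in this state. Jensen's inequality gives
\[
N^{-1}\E\log\langle e^{s\tilde O}\rangle_\pi\le sm+K^4s^2 .
\]

For $|s|\le1$, the third derivative of $\log\langle e^{s\tilde O}\rangle_\pi$ in any one coupling is at most $C_Lz^{-3/2}$. Replace the $Nz/2$ Gaussian couplings by binary ones, one at a time, as in Ref.~\cite{CH}. The first two moments agree, so by Taylor's formula the left side changes by at most $C_Lz^{-1/2}$.

Now apply the entropy inequality in each sample. For either law of the couplings and any state,
\[
s\big(N^{-1}\E_\nu\tilde O-m\big)\le\Delta(\nu)+K^4s^2+C_Lz^{-1/2}.
\]
If $\Delta+z^{-1/2}\le1$, the choice $s=\pm(\Delta+z^{-1/2})^{1/2}$ gives
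\[
|N^{-1}\E_\nu\tilde O-m|\le C_L\big(\Delta(\nu)+z^{-1/2}\big)^{1/2}.
\]
The number $m$ is the same for $\nu$ and $\nu'$. We combine this bound with Eq.~\eqref{eq:approx}, take $L$ large, and then take $\Delta_0$ small and $z_0$ large. This proves Proposition~\ref{pr:stab}.

\section{A solvable reference state}\label{ap:ref}

We prove Proposition~\ref{pr:ref}. The idea is to lock all local overlaps to the global one by a weak long range interaction (see Ref.~\cite{FPR} for overlap locking). Except where $\delta\to0$, limits in this appendix are taken along an arbitrary sequence of graphs and weights with $z\to\infty$. They are therefore uniform in $D$ and $w$.

Let $P$ be the adjacency matrix of $\mathcal G$ divided by $z$, and let $\Pi$ be the matrix with all entries $1/N$. Take Gaussian $J_e$. Let $\mathcal H'$ consist of independent centered Gaussian couplings of variances $\delta(P^2+\Pi)_{xy}$, $x<y$, and independent centered Gaussian fields of variance $\delta$. This defines $\nu^\delta$. Convexity of the relative entropy, Jensen's inequality and Gaussian integration by parts give
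\[
N\Delta(\nu^\delta)\le\E\mean{\mathcal H'}-\E\log\langle e^{\mathcal H'}\rangle_\pi\le\E\mean{\mathcal H'}\le2\delta N ,
\]
where $\mean{\cdot}$ refers to the perturbed system.

That system has the variance profile $V=\beta^2P+\delta(P^2+\Pi)$, whose diagonal plays no role. The entries of $V$ are $O(1/z)$, and its full row sums equal $t=\beta^2+2\delta$. Result 3 applies with $v=\delta$. Let $a_r^\delta$ be given by Eq.~\eqref{eq:ar} with $\mu_{t,\delta}$ in place of $\mu$. By continuity of the Parisi measure, $a_r^\delta\to a_r$ as $\delta\to0$.

\subsection{Locking of the overlaps}

For $w\in[-1,1]^N$ and $W=\mathrm{diag}(w)$, put
\[
\Xi=(1-\Pi)\,WP^2W\,(1-\Pi).
\]
Its row sums vanish, and $|\Xi_{xy}|\le(P^2+3\Pi)_{xy}$. Hence $V+\delta\,\Xi/3$ also satisfies the hypotheses of result 3, with the same $t$.

Write $u=u^{12}$ and $q^{ab}=N^{-1}\sum_xu_x^{ab}$. Integration by parts gives
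\[
\frac d{ds}f(V+s\Xi)\Big|_{s=0}=\frac1{4N}\sum_{x,y}\Xi_{xy}\big(1-\E\mean{u_xu_y}\big)=-\frac1{4N}\,\E\mean{\|PWu-q^{12}Pw\|^2}.
\]
Since $f$ is concave, and both free energies have the same limit,
\begin{equation}\label{eq:lock}
\frac1N\,\E\mean{\|PWu-q^{12}Pw\|^2}\le\frac{12}\delta\big[f(V)-f(V+\delta\,\Xi/3)\big]\longrightarrow0 .
\end{equation}
For $w=1$, this says that $(Pu)_x$, and hence $(P^2u)_x$, approach $q^{12}$ in mean square, on average over $x$. So do the local overlaps of result 3. The array $(q^{ab})$ therefore converges in law to $\mathrm{RPC}(\mu_{t,\delta})$.

Fix a partition $\alpha$ and let $U_j=\mathrm{diag}(u^{\alpha(j)\alpha(j+1)})$. Replacing paths by walks,
\[
\Av\Big[w_\gamma\prod_ju_{x_j}^{\alpha(j)\alpha(j+1)}\Big]=\frac1N\,\mathbf 1\cdot(PW_0U_0)\cdots(PW_rU_r)\mathbf 1+O(1/z).
\]
Apply Eq.~\eqref{eq:lock} from right to left, with the nonrandom vectors $w_r$, $W_{r-1}Pw_r$, and so on. Each application replaces one $U_j$ by the number $q^{\alpha(j)\alpha(j+1)}$. The errors are not amplified, because all the factors are contractions. Equation~\eqref{eq:cum} then gives
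\begin{equation}\label{eq:I}
\Av[w_\gamma g_\gamma(\nu^\delta)]-\beta^rI_r\Av[w_\gamma]\longrightarrow0,\qquad
I_r=\E\sum_\alpha\omega_\alpha\prod_{j=0}^rQ^{\alpha(j)\alpha(j+1)},
\end{equation}
where $Q$ has law $\mathrm{RPC}(\mu_{t,\delta})$.

\subsection{The cascade average}

It remains to show that, for a cascade with any distribution function $\zeta$,
\begin{equation}\label{eq:trace}
I_r=(r+1)\int_0^1\lambda(q)^r\,dq,\qquad\lambda(q)=\int_q^1\zeta(s)\,ds .
\end{equation}
In replica language, this is the known formula for the trace of a power of a Parisi matrix~\cite{MP}. We give a direct proof. By continuity we may assume that the measure has finitely many atoms, the largest being $q_\mathrm{max}$.

Let $Y_0,\dots,Y_r$ be independent centered Gaussian fields on the leaves of the cascade, with the overlap as covariance. Add to each an independent Gaussian noise of variance $1-q_\mathrm{max}$, treated as a thermal variable. Given the leaves of replicas $a$ and $b$, we have $\E\,Y_j^aY_j^b=Q^{ab}$, also for $a=b$. Hence $I_r$ is the mean joint thermal cumulant of $Y_rY_0,Y_0Y_1,\dots,Y_{r-1}Y_r$. Equivalently, it is the coefficient of $s_0\cdots s_r$ in
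\[
F=\E\log\big\langle e^{Y\cdot SY/2}\big\rangle,\qquad\tfrac12\,Y\cdot SY=\sum_{j=0}^rs_jY_{j-1}Y_j ,
\]
where $S$ is symmetric and $Y_{-1}=Y_r$. For small $S$, Gaussian integrability justifies differentiating under the averages.

The standard recursion for cascades~\cite{Panchenko} gives $F=\Psi(0,0)$, where
\[
\partial_q\Psi+\tfrac12\big(\nabla^2\Psi+\zeta\|\nabla\Psi\|^2\big)=0,\qquad\Psi(1,y)=\tfrac12\,y\cdot Sy ,
\]
and $\nabla^2$ is the Laplacian. The matrix $S_q=S(1-\lambda(q)S)^{-1}$ satisfies $dS_q/dq=-\zeta S_q^2$. The solution is therefore $\Psi(q,y)=\frac12y\cdot S_qy+\frac12\int_q^1\Tr S_{q'}\,dq'$, and
\[
F=\frac12\sum_{n\ge0}\Tr S^{n+1}\int_0^1\lambda(q)^n\,dq .
\]
The monomial $s_0\cdots s_r$ occurs only in $\Tr S^{r+1}$. Its coefficient is $2(r+1)$, which counts the starting point and the orientation on the cycle. This proves Eq.~\eqref{eq:trace}. Thus $\beta^rI_r=a_r^\delta$ in Eq.~\eqref{eq:I}, and Proposition~\ref{pr:ref} follows.

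\section{The Parisi measure near zero overlap}\label{ap:parisi}

We prove Lemma~\ref{lem:parisi} from results 1 and 2. The identities below are of the kind used in Ref.~\cite{AC2}. Along the process $X_q$, It\^o's formula gives
\[
d\Phi'=\beta\Phi''\,dW,\qquad d\Phi''=-\beta^2\zeta\,\Phi''^2\,dq+\beta\Phi'''\,dW .
\]
Let $\Gamma(q)=\E\,\Phi'(q,X_q)^2$, so that $d\Gamma/dq=\beta^2\E\,\Phi''^2$. On $[0,q_\mathrm{EA}]$ we have $\Gamma(q)=q$, and hence $\beta^2\E\,\Phi''^2=1$. In particular $\Phi''(0,0)=1/\beta$.

On the other hand, $\Phi''=1-\Phi'^2$ at $q=1$. Integrating the equation for $\Phi''$ gives
\[
\Phi''(0,0)=1-\Gamma(1)+\int_0^1\zeta\,d\Gamma=1-\int\Gamma\,d\mu=1-\int q\,d\mu=\int_0^1\zeta\,dq .
\]
Thus $\Lambda(0)=1$.

Differentiating $\beta^2\E\,\Phi''^2=1$, we obtain
\[
\zeta(q)=\frac{\E\,\Phi'''(q,X_q)^2}{2\,\E\,\Phi''(q,X_q)^3}
\]
for almost every $q<q_\mathrm{EA}$. By right continuity it holds for all such $q$, and $\zeta$ is continuous there. The function $\Phi'''$ is odd in $h$, and $X_q=\beta W_q+O(q)$. Dominated convergence gives
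\[
P_0=\lim_{q\to0}\frac{\zeta(q)}q=\frac{\beta^5}2\,\Phi''''(0,0)^2 .
\]

It remains to see that this does not vanish. By Eq.~\eqref{eq:pde}, the bounded function $U=-\Phi'''$ solves
\[
\partial_qU+\frac{\beta^2}2\big(U''+2\zeta\Phi'\,U'+6\zeta\Phi''\,U\big)=0
\]
on $h>0$, with $U(q,0)=0$ and $U(1,h)=2\sinh h/\cosh^3h>0$. The coefficients are bounded, and continuous on each side of $q=q_\mathrm{EA}$. The strong maximum principle, applied backwards in $q$ on the two strips, gives $U>0$ for $h>0$. Hopf's boundary lemma then gives $U'(0,0)>0$. Hence $P_0>0$.

\end{document}
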